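\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\D}{\mathsf{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}

\begin{document}

\title[Sharp Sobolev inequalities on H-type groups]{Sharp Sobolev inequalities of all orders on H-type groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 43A80; 46E35; 22E25.}
\keywords{Hardy-Littlewood-Sobolev inequality; Folland-Stein inequality; H-type group; best constant}

\begin{abstract}
Let $G$ be any H-type group, with homogeneous dimension $Q$ and center of dimension $n$. We find the optimal constant and all extremals of the diagonal Hardy-Littlewood-Sobolev inequality on $G$ for $2n-2\leq\lambda<Q-2$. With the known case $\lambda\geq Q-2$, this gives the sharp Sobolev inequality for every positive conformal power of the sub-Laplacian on every H-type group. The proof rests on a Pohozaev inequality in the Siegel domain, which bounds the number of vector-valued zero modes attached to an extremal.
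\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a Carnot group with horizontal gradient $\nabla_G$, sub-Laplacian $\Delta_G$ and homogeneous dimension $Q>2$. The $L^2$ Folland-Stein inequality \cite{fo,fs1} is
\begin{equation}\label{1.1}
\int_G|\nabla_Gu|^2d\xi\geq S\Big(\int_G|u|^{\frac{2Q}{Q-2}}d\xi\Big)^{\frac{Q-2}{Q}}.
\end{equation}
Its dual belongs to the family of Hardy-Littlewood-Sobolev inequalities
\begin{equation}\label{1.2}
\Big|\iint_{G\times G}\frac{\overline{f(\xi)}g(\eta)}{\rho(\eta^{-1}\circ\xi)^{\lambda}}\,d\xi d\eta\Big|\leq C\|f\|_p\|g\|_p,\qquad 0<\lambda<Q,\quad p=\frac{2Q}{2Q-\lambda},
\end{equation}
where $\rho$ is a homogeneous norm.

On the Heisenberg group $\mathbb{H}^N=\mathbb{C}^N\times\R$, the optimal constant in \eqref{1.1} is due to Jerison and Lee \cite{jl}. Frank and Lieb \cite{fl} treated the whole family \eqref{1.2}.

\begin{theorem}[Frank-Lieb]\label{th1.1}
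Let $G=\mathbb{H}^N$, $\rho(z,t)=(|z|^4+t^2)^{1/4}$ and $0<\lambda<Q$. The optimal constant in \eqref{1.2} is attained exactly when, up to a common translation and dilation, $f$ and $g$ are multiples of $((1+|z|^2)^2+t^2)^{-\frac{2Q-\lambda}{4}}$.
\end{theorem}

Hang and Wang \cite{hw} simplified the proof. Christ, Liu and Zhang \cite{clz1,clz2} obtained the analogue on the quaternionic Heisenberg groups for $\lambda\geq4$ and on the octonionic one for $\lambda\geq12$. These proofs move the problem to a homogeneous sphere and diagonalize the kernel there. This is possible for the groups of Iwasawa type, which form a small part of the H-type groups of Kaplan \cite{k}.

By \cite[Theorem A.2]{bu}, an H-type group is $G=\R^m\times\R^n$ with the law
\[
(x,t)\circ(x',t')=\Big(x+x',\ \big(t_j+t_j'+\tfrac12\langle x,U^{(j)}x'\rangle\big)_{j=1}^n\Big),
\]
where $U^{(1)},\dots,U^{(n)}$ are skew-symmetric, orthogonal and pairwise anticommuting. Here $Q=m+2n$ and the dilations are $\delta_r(x,t)=(rx,r^2t)$. We put
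\[
\rho(x,t)=\Big(\frac{|x|^4}{16}+|t|^2\Big)^{\frac14},\quad w(x,t)=\Big(1+\frac{|x|^2}{4}\Big)^2+|t|^2,\quad V=2^m\pi^{\frac{m+n}{2}}\frac{\Gamma(\frac{m+n}{2})}{\Gamma(m+n)}.
\]
The following problem goes back to \cite{fl}; see the introduction of \cite{clz1}.

\smallskip
\textbf{Conjecture.} On every H-type group, the optimal constant in \eqref{1.2} is attained at $f=g=w^{-\frac{2Q-\lambda}{4}}$.
\smallskip

Garofalo and Vassilev \cite{gv} showed that $w^{-(Q-2)/4}$ solves the Euler-Lagrange equation of \eqref{1.1}, and Q.~Yang \cite{y} proved that it is an extremal. This is the case $\lambda=Q-2$, whose extremals were later classified by Z.~Yang \cite{zy}. Wang and Q.~Yang \cite{wy} found the sharp fractional Sobolev inequalities of order less than two, which correspond to $Q-2<\lambda<Q$. The proofs in \cite{y,wy} use that the energy is a Dirichlet form, and this fails for every $\lambda<Q-2$. Our main result concerns these higher orders.

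\begin{theorem}\label{th1.2}
Let $G$ be an H-type group, and let $\lambda>0$ satisfy $2n-2\leq\lambda<Q-2$. The optimal constant in \eqref{1.2} is
\[
C_{m,n,\lambda}=\frac{2^{1-n+\frac\lambda2}\,\pi^{\frac{m+n+1}{2}}\,\Gamma(\frac{Q-\lambda}{2})}{\Gamma(\frac{2Q-\lambda}{4})\,\Gamma(\frac{2Q-\lambda-2n+2}{4})}\,V^{\frac{\lambda}{Q}-1}.
\]
Nonzero $f,g$ give equality if and only if, up to a common translation and dilation, both are multiples of $w^{-\frac{2Q-\lambda}{4}}$.
\end{theorem}

For $n=1,3,7$ the threshold $2n-2$ is the one in \cite{fl,clz1,clz2}. As an application we consider the conformal powers of the sub-Laplacian (see \cite{ch,rt}),
\[
\mathcal{L}_s=(2|T|)^s\,\frac{\Gamma\big(\frac{-\Delta_G}{2|T|}+\frac{1+s}{2}\big)}{\Gamma\big(\frac{-\Delta_G}{2|T|}+\frac{1-s}{2}\big)},\qquad |T|=(-\Delta_t)^{1/2}.
\]
For example, $\mathcal{L}_1=-\Delta_G$ and $\mathcal{L}_2=\Delta_G^2+\Delta_t$. The spectrum of $-\Delta_G/(2|T|)$ is $\frac m4+\{0,1,2,\dots\}$. Hence $\mathcal{L}_s$ is positive for $0<s<\frac m2+1$. For $s\geq\frac m2+1$ it has a kernel or a negative part, and no Sobolev inequality holds. Let $W_0^{s,2}(G)$ be the completion of $C_0^\infty(G)$ in the norm $\langle\mathcal{L}_su,u\rangle^{1/2}$.

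\begin{theorem}\label{th1.3}
Let $1<s<\frac m2+1$. For every $u\in W_0^{s,2}(G)$,
\[
\langle\mathcal{L}_su,u\rangle\geq4^s\,\frac{\Gamma(\frac{Q+2s}{4})\Gamma(\frac{m+2+2s}{4})}{\Gamma(\frac{Q-2s}{4})\Gamma(\frac{m+2-2s}{4})}\,V^{\frac{2s}{Q}}\Big(\int_G|u|^{\frac{2Q}{Q-2s}}d\xi\Big)^{\frac{Q-2s}{Q}}.
\]
Equality holds if and only if $u$ is a multiple of $w^{-\frac{Q-2s}{4}}$, up to translation and dilation.
\end{theorem}

The limit $s\to1$ recovers the inequality of \cite{y}. Together with \cite{wy}, the sharp inequality is now known for every order at which it can hold. Both theorems follow from a classification of the solutions of Morse index one. We write
\[
Kf(\xi)=\int_G\rho(\eta^{-1}\circ\xi)^{-\lambda}f(\eta)\,d\eta,\qquad q=\frac{2Q-\lambda}{\lambda}=\frac{1}{p-1}.
\]

\begin{theorem}\label{th1.4}
Let $\lambda$ be as in Theorem \ref{th1.2}, and let $u\in L^{q+1}(G)$ be a positive solution of $u=K(u^q)$. Suppose that
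\begin{equation}\label{1.3}
\int_G\varphi K\varphi\,d\xi\leq\frac1q\int_Gu^{1-q}\varphi^2d\xi
\end{equation}
for all real $\varphi$ with $\varphi/u^q$ bounded and $\int_Gu\varphi\,d\xi=0$. Then $u$ is a multiple of $w^{-\lambda/4}$, up to translation and dilation.
\end{theorem}

To prove this we extend $u$ to a solution $F$ of a nonlinear equation in the Siegel domain over $G$. Certain derivatives of $F$ are zero modes of a linear operator on $\R^m$-valued functions. A Pohozaev inequality in the normal direction shows that \eqref{1.3} leaves room for at most $m$ zero modes. The resulting linear dependences give first cylindrical symmetry and then the formula for $u$.

We take the idea of a nonlinear extension with a preserved subharmonicity from Liao and Zhou \cite{lz} and Xu and H.~Yang \cite{xy}, who use it for the second order equation on $\mathbb{H}^N$. Lemmas \ref{lm2.4} and \ref{lm3.2} are modelled on their constructions. Their symmetry proofs rely on the complex structure of the Siegel domain of $\mathbb{H}^N$, and we replace that step by Lemmas \ref{lm2.5} and \ref{lm3.3}. The use of the second variation in this problem is due to Frank and Lieb \cite{fl}.

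\begin{remark}
We do not prove the conjecture for $0<\lambda<2n-2$. There the kernel is not positive definite, and Lemma \ref{lm2.1} fails. We also do not remove assumption \eqref{1.3} from Theorem \ref{th1.4}.
\end{remark}

\section{Preliminaries on H-type groups}

From now on $\lambda$ is as in Theorem \ref{th1.2}. We set
\[
N=\frac m2,\quad h=\frac Q2,\quad\alpha=\frac\lambda4,\quad\beta=h-\alpha,\quad\gamma=\alpha-\frac{n-1}{2},\quad s=\beta-\alpha.
\]
The hypotheses on $\lambda$ say that $\alpha>0$, $\gamma\geq0$ and $s>1$. Note that $q=\beta/\alpha$ and $2\gamma=N+1-s$.

Let $E_0=I$ and $E_j=-U^{(j)}$ for $1\leq j\leq n$. Then
\begin{equation}\label{2.1}
E_i^TE_j+E_j^TE_i=E_iE_j^T+E_jE_i^T=2\delta_{ij}I,\qquad0\leq i,j\leq n.
\end{equation}
For $Y=(Y_0,Y')\in\R\times\R^n$ put $\bar Y=(Y_0,-Y')$ and $\hat Y=\sum_iY_iE_i$, so that $\hat Y\hat Y^T=|Y|^2I$. For a scalar function $\phi$ on $\R^{1+n}$, let $\D\phi=\sum_i(\partial_i\phi)E_i$.

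The Siegel domain is
\[
\Omega=\Big\{z=(x,Z)\in\R^m\times\R^{1+n}:\ Z=(y,t),\ a(z):=y-\frac{|x|^2}{4}>0\Big\},
\]
with Lebesgue measure $dz$. We identify $\partial\Omega$ with $G$ by the coordinates $(x,t)$, and put $\jz=1+|Z|$. \emph{Derivatives in $x$ are always taken at fixed $Z$}, and $\D$ acts in $Z$. For $z,z'\in\overline\Omega$ we write $a=a(z)$, $b=a(z')$ and
\[
\sigma=\sigma(z,z')=Z+\bar Z'-\tfrac12\big(\langle x,E_ix'\rangle\big)_{i=0}^n\in\R^{1+n}.
\]
Then $\sigma_0=a+b+|x-x'|^2/4$, and $|\sigma(\xi,\eta)|=\rho(\eta^{-1}\circ\xi)^2$ on $G\times G$.

Left translation by $\eta=(v,\tau)$ extends to the affine map
\[
\ell_\eta(x,Z)=\Big(x+v,\ Z+\big(\tfrac14|v|^2,\tau\big)+\tfrac12\big(\langle x,E_iv\rangle\big)_{i=0}^n\Big).
\]
It preserves $a$, $\sigma$ and $dz$, commutes with $\partial_y$, and satisfies
\begin{equation}\label{2.2}
\nabla_x(F\circ\ell_\eta)=\big(\nabla_xF+\tfrac12(\D F)v\big)\circ\ell_\eta .
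\end{equation}

For $\ep\geq0$ let $k^\ep(Y)=|Y+(\ep,0)|^{-2\alpha}$. The kernel of $K$ is $k^0(\sigma)$, and
\begin{equation}\label{2.3}
k_j:=\Delta^jk^\ep=4^j(\alpha)_j(\gamma)_j\,|Y+(\ep,0)|^{-2\alpha-2j}\geq0,
\end{equation}
where $(\cdot)_j$ is the rising factorial. For $\kappa=(\kappa_0,\mu)\in\R\times\R^n$ put
\[
e_\kappa(Y)=e^{-\kappa_0Y_0+i\mu\cdot Y'},\qquad\Theta=\kappa_0I-i\sum_{j=1}^n\mu_jE_j,\qquad d=\kappa_0^2-|\mu|^2.
\]
The matrix $\Theta$ is Hermitian with eigenvalues $\kappa_0\pm|\mu|$, and
\begin{equation}\label{2.4}
\D e_\kappa=-\Theta e_\kappa,\qquad\Delta e_\kappa=d\,e_\kappa,\qquad\Theta^2=2\kappa_0\Theta-d.
\end{equation}

\begin{lemma}\label{lm2.1}
There is a positive measure $\omega$ on $\{\kappa_0\geq|\mu|,\ \kappa_0>0\}$ such that $k^0(Y)=\int e_\kappa(Y)\,d\omega(\kappa)$ for $Y_0>0$. For each such $\kappa$, the kernel $e_\kappa(\sigma)$ is Hermitian and positive semidefinite on $\overline\Omega$. In particular $K$ is positive semidefinite.
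\end{lemma}

\begin{proof}
For $\gamma>0$, the Gamma integral of the Lorentz cone \cite[Chapter VII]{fk} gives
\begin{equation}\label{2.5}
d\omega=\frac{(\kappa_0^2-|\mu|^2)^{\gamma-1}}{2^{2\alpha-1}\pi^{\frac{n-1}{2}}\Gamma(\alpha)\Gamma(\gamma)}\,d\kappa_0\,d\mu.
\end{equation}
For $\gamma=0$ we have $n\geq2$ and $k^0$ is the Newton kernel of $\R^{1+n}$. Then $\omega$ is a multiple of $d\mu/|\mu|$ on $\{\kappa_0=|\mu|\}$. Next,
\[
e_\kappa(\sigma)=e_\kappa(Z)\,\overline{e_\kappa(Z')}\,\exp\big(\tfrac12x^T\Theta x'\big).
\]
Since $\Theta\geq0$, the Schur product theorem applies. For the last assertion, let $\ep\to0$ in $k^\ep(\sigma)=\int e_\kappa(\sigma)e^{-\ep\kappa_0}d\omega$.
\end{proof}

We now extend $K$ to $\overline\Omega$. Write $a^{[j]}=a^j/j!$ for $j\geq0$, and \emph{let $b^{[-1]}dz'$ denote the Haar measure $dx'dt'$ on $\partial\Omega$}. For $l=0,1,2$ define
\[
\A_l[\phi]S(z)=\sum_{j\geq0}a^{[j]}\int(\Delta^j\phi)(\sigma)\,S(z')\,b^{[j+l-1]}dz'.
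\]
The two operators that we need are
\[
\K^\ep=\A_0[k^\ep],\qquad\T^\ep=-\A_1[\D k^\ep].
\]
The first acts on scalar functions and the second on $\R^m$-valued functions. Let $\Po^\ep$ be the term $j=0$ of $\K^\ep$, which depends only on $S|_G$. We omit the superscript when $\ep=0$. These operators commute with the maps $\ell_\eta$. By \eqref{2.3}, $\K S\geq\Po S\geq0$ if $S\geq0$. Moreover
\[
(\K S)|_G=(\Po S)|_G=K(S|_G).
\]
For $\ep>0$ we have $4ab/|\sigma+(\ep,0)|^2\leq a/(a+\ep)$. So if $\phi$ is a derivative of $k^\ep$ of order $l$, the series for the kernel of $\A_l[\phi]$ converges with all its $z$-derivatives, uniformly for bounded $z$ and all $z'$. This justifies the termwise computations below.

\begin{lemma}\label{lm2.2}
Let $S$ and $H$ be Borel functions on $\overline\Omega$ with $|S|,|H|\leq\jz^{-2\beta}$. Uniformly in $\ep>0$,
\begin{gather*}
|\K^\ep S|+|\nabla_x\K^\ep S|+\jz|\nabla_Z\K^\ep S|\leq C\jz^{-2\alpha},\\
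|\T^\ep H|+|\partial_y\T^\ep H|\leq C\jz^{-2\alpha},
\end{gather*}
and $\Po^\ep S$ obeys the first bound as well. The bounds remain true when absolute values are taken inside the sums and integrals. Consequently $\K^\ep S\to\K S$ and $\T^\ep H\to\T H$ at every point of $\overline\Omega$, and the limits obey the corresponding local Lipschitz bounds.
\end{lemma}

\begin{proof}
Put $\zeta=4ab/|\sigma|^2$ and $M=|\sigma|^{-2\alpha-2}(1-\zeta)^{-\alpha-\gamma-1}$. By \eqref{2.3} and Stirling's formula, for $i\leq1$ and $l\leq2$,
\[
a^{[j]}b^{[j]}|\nabla^lk_{j+i}(\sigma)|\leq C(1+j)^{\alpha+\gamma-2+2i+l}\,\zeta^j\,|\sigma|^{-2\alpha-2i-l}.
\]
Also $a^{[j+1]}\leq a^{[j]}|\sigma|/(j+1)$, and likewise for $b$. Hence the kernels of $\K^\ep-\Po^\ep$ and $\T^\ep$ are at most $C|\sigma|M$, and their first derivatives with respect to $a$ and $\sigma$ are at most $CM$. A derivative in $x$ costs a further factor $|x|+|x'|\leq C(\jz+|\sigma|)$. So it suffices to prove, for $i=0,1$,
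\begin{equation}\label{2.6}
\int_\Omega\frac{|\sigma|^iM}{\langle z'\rangle^{2\beta}}\,dz'\leq C\jz^{i-2\alpha-2},\qquad\int_G\frac{|\sigma|^{i-2\alpha-1}}{\langle\xi'\rangle^{2\beta}}\,d\xi'\leq C\jz^{i-2\alpha-1}.
\end{equation}

We first show that
\begin{equation}\label{2.7}
\int_{|\sigma|\leq R}M\,dz'+\int_{|\sigma|\leq R}|\sigma|^{-2\alpha-1}d\xi'\leq CR^{s-1}.
\end{equation}
After a translation, $x=0$ and $t=0$, so that $|\sigma|\geq|Z'|$. The set $\{|Z'|\leq R\}$ has measure $CR^{h+1}$ in $\Omega$ and $CR^h$ in $G$. As $h=2\alpha+s$ and $s>1$, this bounds the second integral and the part of the first where $\zeta\leq\frac12$. On $\{\zeta\geq\frac12\}$ the quantities $a$, $b$ and $|\sigma|$ are comparable, and by dilation the integral of $M$ over this set is $Ca^{s-1}$. The constant is finite. Indeed, for $a=1$ the set is compact,
\[
|\sigma|^2(1-\zeta)\geq(1-b)^2+\tfrac12|x'|^2+|t'|^2,
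\]
and $2(\alpha+\gamma+1)=m+n+3-2s<\dim\Omega$. This proves \eqref{2.7}.

The definition of $\sigma$ gives $|Z|\leq2|\sigma|+6|Z'|$. So on $\{\zeta\geq\frac12\}\cup\{|\sigma|\leq\jz/4\}$ we have $\langle z'\rangle\geq c\jz$ and $|\sigma|\leq C\jz$. By \eqref{2.7}, this set contributes at most $C\jz^{i-h-1}\leq C\jz^{i-2\alpha-2}$ to each integral in \eqref{2.6}. On its complement the numerators are bounded by the right-hand sides of \eqref{2.6}. Finally, $\langle z'\rangle^{-2\beta}$ is integrable on $\Omega$ and on $G$, because $2\beta=h+s>h+1$.
\end{proof}

\begin{lemma}\label{lm2.3}
Let $S$ be Lipschitz in $x$ for each $Z$, with $|S|+|\nabla_xS|\leq C\jz^{-2\beta}$. Let $\ep>0$, and let $\phi$ be a derivative of $k^\ep$ of order $l\in\{0,1\}$. Then
\begin{equation}\label{2.8}
\nabla_x\A_l[\phi]S=-\A_{l+1}[\D\phi]\nabla_xS\quad\text{in }\Omega,
\end{equation}
and this holds separately for the contribution of each fixed $Z'$. If $S$ is locally Lipschitz on $\overline\Omega$ and also $|\nabla_ZS|\leq C\jz^{-2\beta}$, then for all $v\in\R^m$,
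\begin{equation}\label{2.9}
\nabla_x\K S=\T\nabla_xS,\qquad(\D\K S)v=\T\big((\D S)v\big)\qquad\text{a.e. in }\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_j=\Delta^j\phi$, evaluated at $\sigma$, and fix $Z'$. We have $\nabla_x\phi_j=-\frac12(\D\phi_j)x'$ and $\nabla_xa^{[j+1]}=-\frac12a^{[j]}x$. So the coefficient of $a^{[j]}$ on the left of \eqref{2.8} is
\begin{equation}\label{2.10}
-\frac12\int\Big(b^{[j+l-1]}(\D\phi_j)x'+b^{[j+l]}\phi_{j+1}\,x\Big)S\,dx'.
\end{equation}
The integral is over the ball $|x'|^2\leq4y'$, and $b^{[-1]}dx'$ is $2/|x'|$ times surface measure on its boundary. The divergence theorem reads
\[
\int b^{[i]}\nabla_{x'}\Psi\,dx'=\frac12\int b^{[i-1]}\Psi\,x'\,dx',\qquad i\geq0.
\]
By \eqref{2.1},
\[
\sum_iE_i\nabla_{x'}\partial_i\phi_j=-\frac12\sum_{i,r}(\partial_i\partial_r\phi_j)E_iE_r^Tx=-\frac12\phi_{j+1}\,x.
\]
These two formulas show that $-\int b^{[j+l]}(\D\phi_j)\nabla_{x'}S\,dx'$ equals \eqref{2.10}, which proves \eqref{2.8}. Taking $l=0$ and letting $\ep\to0$ gives the first identity in \eqref{2.9}. Applying it to $S\circ\ell_\eta$ and using \eqref{2.2} gives the second.
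\end{proof}

We call a continuous function $S\geq0$ on $\overline\Omega$ \emph{admissible} if, for all $\eta\in G$ and all $Z$, the function $x\mapsto S(\ell_\eta(x,Z))$ is subharmonic in the ball $|x|^2<4y$.

\begin{lemma}\label{lm2.4}
Let $0\leq S\leq C\jz^{-2\beta}$. Then $\Po S$ is admissible. If $S$ is admissible, then so is $\K S$, and
\begin{equation}\label{2.11}
N\partial_y\K S\leq(s-1)\,\partial_y\Po S\quad\text{a.e. in }\Omega.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lm2.2} it suffices to treat $\ep>0$. By translation invariance, we only need to check subharmonicity for $\eta=0$, and \eqref{2.11} at points with $x=0$. The first assertion follows from $\Delta_xk^\ep(\sigma)=\frac14|x'|^2k_1(\sigma)\geq0$.

If $S$ is smooth in $x'$, two applications of \eqref{2.8} and \eqref{2.1} give
\[
\Delta_x\K^\ep S=\sum_{i,r}\A_2[\partial_i\partial_rk^\ep]\,\langle E_i\nabla_x,E_r\nabla_x\rangle S=\A_2[k_1]\Delta_xS,
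\]
separately for each $Z'$. The kernel on the right is nonnegative. A subharmonic function that is continuous on a closed ball is a uniform limit of smooth subharmonic functions. So if $S$ is admissible, the contribution of each $Z'$ is subharmonic in $x$, and $F=\K^\ep S$ is admissible.

By \eqref{2.2}, $\Delta_x(F\circ\ell_\eta)\circ\ell_\eta^{-1}$ is a quadratic polynomial in $v$ with leading part $\frac14|v|^2\Delta_ZF$. Hence $\Delta_ZF\geq0$. With $L=\Delta_x+y\Delta_Z+N\partial_y$ we therefore have $N\partial_yF\leq LF$. At $x=0$, where $a=y$, direct differentiation gives
\[
L\big(a^{[j]}k_j(\sigma)\big)=a^{[j]}\big((\sigma_0-b)k_{j+1}+(N+2j)\partial_0k_j\big)+(j-1)a^{[j-1]}k_j,
\]
the last term being absent for $j=0$. Multiply by $b^{[j-1]}$ and sum over $j$. Since $b\,b^{[j-1]}=jb^{[j]}$, the terms containing $-b$ cancel the last terms. By \eqref{2.3}, $(\sigma_0+\ep)k_{j+1}=-2(\gamma+j)\partial_0k_j$, and so
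\[
\sigma_0k_{j+1}+(N+2j)\partial_0k_j\leq(N-2\gamma)\partial_0k_j=(s-1)\partial_0k_j\leq0.
\]
Keeping only $j=0$, we obtain $LF\leq(s-1)\partial_y\Po^\ep S$ at $x=0$.
\end{proof}

The next lemma is the Pohozaev inequality.

\begin{lemma}\label{lm2.5}
Let $H:\overline\Omega\to\R^m$ be Borel and locally Lipschitz in $y$, with $|H|+|\partial_yH|\leq C\jz^{-2\beta}$. Then
\begin{equation}\label{2.12}
\int_G\langle H,KH\rangle\,d\xi+2\int_\Omega\langle\partial_yH,\T H\rangle\,dz\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\kappa$ as in Lemma \ref{lm2.1}. On $\mathbb{C}^m$-valued measures consider the positive semidefinite Hermitian form
\[
(\nu,\nu')=\iint e_\kappa(\sigma)\,\overline{d\nu(z)}\cdot d\nu'(z'),
\]
with seminorm $\|\cdot\|$. Let $\nu_j=Ha^{[j]}dz$ for $j\geq-1$, so that $\nu_{-1}$ is carried by $G$. Let $\dot\nu_j=(\partial_yH)a^{[j]}dz$ for $j\geq0$. Integration by parts in $y$ gives $(\dot\nu_j,\cdot)=(\kappa_0\nu_j-\nu_{j-1},\cdot)$. By the last identity in \eqref{2.4},
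\[
2\operatorname{Re}(\dot\nu_j,\Theta\nu_j)=\|\Theta\nu_j-\nu_{j-1}\|^2+d\|\nu_j\|^2-\|\nu_{j-1}\|^2.
\]
Multiply by $d^j\geq0$ and sum. The last two terms telescope, and for every $J$ we get
\[
\|\nu_{-1}\|^2+2\operatorname{Re}\sum_{j=0}^Jd^j(\dot\nu_j,\Theta\nu_j)\geq0.
\]
Now integrate against $e^{-\ep\kappa_0}d\omega(\kappa)$. Fubini's theorem applies, since $|e_\kappa(\sigma)|\leq e^{-\kappa_0(a+b)}$, $d\leq\kappa_0^2$, and $H$ and $\partial_yH$ are integrable. By \eqref{2.4} the result is \eqref{2.12} with $k^\ep$ in place of $k^0$ and with the series for $\T^\ep$ cut off at $J$. Let $J\to\infty$ and $\ep\to0$, using Lemma \ref{lm2.2} and dominated convergence.
\end{proof}

A general H-type group has no Kelvin transform, but functions of $Z$ alone have one; compare the reduction to a half-space in \cite{gv}. Let $Z^*=\bar Z/|Z|^2$, and for such functions put
\[
\mathcal{I}_cS(Z)=|Z|^{-2c}S(Z^*),\qquad\mathcal{J}_cH(Z)=|Z|^{-2c-2}\hat Z\,H(Z^*).
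\]

\begin{lemma}\label{lm2.6}
Let $S$ and $H$ be independent of $x$, with $|S|,|H|,|\mathcal{J}_\beta H|\leq C\jz^{-2\beta}$. Then $\K S$ and $\T H$ are independent of $x$, and in $\Omega$,
\begin{equation}\label{2.13}
\mathcal{I}_\alpha\K S=\K\mathcal{I}_\beta S,\qquad\mathcal{J}_\alpha\T H=\T\mathcal{J}_\beta H.
\end{equation}
For every locally Lipschitz function $F$ of $Z$,
\begin{equation}\label{2.14}
\mathcal{J}_c\D\mathcal{I}_cF=-\big(2cF\,I+(\D F)\hat Z^T\big)\quad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
Independence of $x$ follows from \eqref{2.8} with $l=0,1$, by letting $\ep\to0$. So we may evaluate at $x=0$, where $\sigma=Z+\bar Z'$. Since $\int b^{[i]}dx'=(4\pi)^N(y')^{[i+N]}$ for $i\geq-1$, we find
\begin{align*}
\K S(Z)&=\int_{y'>0}\frac{\Phi_0}{|Z+\bar Z'|^{2\alpha}}\,S(Z')\,(y')^{N-1}dZ',\\
\T H(Z)&=\int_{y'>0}\frac{\Phi_1}{|Z+\bar Z'|^{2\alpha+2}}\,(\hat Z+\hat Z'^T)H(Z')\,(y')^{N}dZ',
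\end{align*}
where $\Phi_0$ and $\Phi_1$ are scalar functions of $yy'/|Z+\bar Z'|^2$. The inversion satisfies
\[
y^*=\frac{y}{|Z|^2},\qquad dZ^*=\frac{dZ}{|Z|^{2n+2}},\qquad\widehat{Z^*}+\widehat{Z'^*}^{\,T}=\hat Z^{-1}(\hat Z+\hat Z'^T)\frac{\hat Z'}{|Z'|^2}.
\]
In particular it leaves $\Phi_0$ and $\Phi_1$ unchanged. Changing variables and using $\alpha+\beta=N+n$ gives \eqref{2.13}.

By \eqref{2.1}, the reflection of a vector $X$ in the hyperplane $Y^\perp$ corresponds to the matrix $-\hat Y\hat X^T\hat Y/|Y|^2$. The chain rule therefore gives
\[
\D\mathcal{I}_cF(Y)=-|Y|^{-2c-2}\,\hat Y\Big(2cF(Y^*)I+(\D F)(Y^*)\frac{\hat Y}{|Y|^2}\Big).
\]
Setting $Y=Z^*$ yields \eqref{2.14}.
\end{proof}

\section{Proof of Theorems \ref{th1.2}, \ref{th1.3} and \ref{th1.4}}

We use the non-sharp inequality \cite{fo}
\begin{equation}\label{3.1}
\|K\psi\|_r\leq C\|\psi\|_{r_1},\qquad\frac{1}{r_1}=\frac1r+\frac sh,\quad\frac Q\lambda<r<\infty.
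\end{equation}
In the first three lemmas, $u$ is as in Theorem \ref{th1.4} and $f=u^q$. We begin with its decay, which follows from the usual regularity lifting argument.

\begin{lemma}\label{lm3.1}
We have $c\langle\xi\rangle^{-2\alpha}\leq u(\xi)\leq C\langle\xi\rangle^{-2\alpha}$ on $G$.
\end{lemma}

\begin{proof}
The lower bound is immediate from $u=Kf$. Fix $r>Q/\lambda$. Since $u^{q-1}\in L^{h/s}$, we can write $u^{q-1}=A_1+A_2$, where $A_1$ is small in $L^{h/s}$ and $A_2u$ is bounded with compact support. By \eqref{3.1}, the map $\psi\mapsto K(A_1\psi)$ is a contraction on both $L^r$ and $L^{q+1}$. Solving $u=K(A_1u)+K(A_2u)$ by a Neumann series shows that $u\in L^r$. As $q>Q/\lambda$, it follows that $f\in L^r$ for all $1\leq r<\infty$. Hence $u$ is bounded.

Let $\Sigma_j=\{2^j\leq\rho<2^{j+1}\}$ and $\Sigma_j'=\Sigma_{j-1}\cup\Sigma_j\cup\Sigma_{j+1}$. On $\Sigma_j$,
\begin{equation}\label{3.2}
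u\leq C2^{-j\lambda}\|f\|_1+K(1_{\Sigma_j'}f).
\end{equation}
For large $r$ put $m_j=2^{j(\lambda-Q/r)}\|u\|_{L^r(\Sigma_j)}$. By \eqref{3.1} and \eqref{3.2},
\[
m_j\leq C+\ep_j(m_{j-1}+m_j+m_{j+1}),\qquad\ep_j=C\|u^{q-1}\|_{L^{h/s}(\Sigma_j')}\to0.
\]
Since $m_j\leq C2^{j\lambda}$, the number $M_j=\sup_{i\geq0}2^{-\lambda|i-j|}m_i$ is finite. The last inequality gives $M_j\leq C+\frac12M_j$, so $(m_j)_{j\geq0}$ is bounded. By H\"older's inequality, the last term in \eqref{3.2} is then at most $C2^{j(Q-\lambda-q\lambda)}=C2^{-jQ}$. Thus $u\leq C\rho^{-\lambda}$.
\end{proof}

\begin{lemma}\label{lm3.2}
There is a positive, locally Lipschitz function $F$ on $\overline\Omega$ such that $F=\K(F^q)$, $F|_G=u$, and, almost everywhere,
\[
F+|\nabla_xF|+\jz|\nabla_ZF|\leq C\jz^{-2\alpha},\qquad F\geq c\jz^{-2\alpha},\qquad\partial_yF<0.
\]
\end{lemma}

\begin{proof}
Let $F_0=\Po f$ and $F_{i+1}=\K(F_i^q)$. By Lemmas \ref{lm2.4} and \ref{lm3.1}, $F_0$ is admissible, and it equals $u$ on $G$. Suppose that $F_i$ has these two properties. The maximum principle in the ball $|x|^2\leq4y$ gives
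\[
F_i(x,Z)\leq\max_{|x'|^2=4y}u(x',t)\leq C\jz^{-2\alpha},
\]
with $C$ independent of $i$. So $F_i^q$ is admissible and at most $C\jz^{-2\beta}$. By Lemma \ref{lm2.4}, $F_{i+1}$ is admissible, and it equals $Kf=u$ on $G$.

Since $F_1\geq F_0$ and $\K$ preserves order, the sequence increases. By Lemma \ref{lm2.2} it converges locally uniformly to an admissible solution $F$ that obeys the upper bounds. Also $F\geq\Po f\geq c\jz^{-2\alpha}$. Finally, \eqref{2.11} gives $N\partial_yF\leq(s-1)\partial_y\Po f<0$.
\end{proof}

Put $W=qF^{q-1}$. Then $W+|\partial_yW|\leq C\jz^{-2s}$ and $\partial_yW<0$ a.e. Define the space of zero modes
\[
\mathcal{N}=\big\{g:\Omega\to\R^m\ :\ \jz^{2\alpha}g\in L^\infty(\Omega),\ \ g=\T(Wg)\ \text{a.e.}\big\}.
\]
By \eqref{2.9} with $S=F^q$, this space contains $\nabla_xF$ and $(\D F)v$ for all $v\in\R^m$. The main step is the following.

\begin{lemma}\label{lm3.3}
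We have $\mathcal{N}=\{(\D F)v:v\in\R^m\}$.
\end{lemma}

\begin{proof}
Since $|(\D F)v|=|\nabla_ZF||v|$, the right-hand side has dimension $m$. So it suffices to show that $\dim\mathcal{N}\leq m$.

We represent $g\in\mathcal{N}$ by $\T(Wg)$, which is defined at every point of $\overline\Omega$. By Lemma \ref{lm2.2}, $H=Wg$ satisfies the hypotheses of Lemma \ref{lm2.5}. We have $\T H=g$ and
\[
2\langle\partial_yH,g\rangle=\partial_y\big(W|g|^2\big)+(\partial_yW)|g|^2.
\]
The first term on the right integrates to $-\int_GW|g|^2d\xi$. Thus \eqref{2.12} becomes
\begin{equation}\label{3.3}
\int_G\langle H,KH\rangle\,d\xi-\frac1q\int_Gu^{1-q}|H|^2d\xi\geq\int_\Omega(-\partial_yW)|g|^2dz.
\end{equation}
On $G$ we have $|H|\leq Cu^q$, by Lemma \ref{lm3.1}. If $\int_GuH\,d\xi=0$, then \eqref{1.3} applies to each component of $H$. The left side of \eqref{3.3} is then nonpositive, and so $g=0$. Hence the linear map $g\mapsto\int_GuWg\,d\xi\in\R^m$ is injective on $\mathcal{N}$.
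\end{proof}

\textbf{Proof of Theorem \ref{th1.4}.} By Lemma \ref{lm3.3}, $\nabla_xF=-\frac12(\D F)v$ for some $v\in\R^m$. By \eqref{2.2}, $F\circ\ell_{(v,0)}$ is independent of $x$. The hypotheses and the conclusions of Lemma \ref{lm3.2} are invariant under translations, so we may assume that $F=F(Z)$.

Let $S=F^q$. By \eqref{2.13}, $\mathcal{I}_\alpha F=\K\mathcal{I}_\beta S$, and $\mathcal{I}_\beta S=(\mathcal{I}_\alpha F)^q\leq C\jz^{-2\beta}$. By Lemma \ref{lm2.2}, $\mathcal{I}_\alpha F$ extends to a locally Lipschitz function on $\overline\Omega$, and $|\nabla_Z\mathcal{I}_\beta S|\leq C\jz^{-2\beta}$. So \eqref{2.9} gives
\[
\D\mathcal{I}_\alpha F=\T\D\mathcal{I}_\beta S,
\]
column by column. Put $\chi=2\alpha F\,I+(\D F)\hat Z^T$, so that $|\chi|\leq C\jz^{-2\alpha}$. By \eqref{2.14} and $q\alpha=\beta$,
\[
\mathcal{J}_\alpha\D\mathcal{I}_\alpha F=-\chi,\qquad\mathcal{J}_\beta\D\mathcal{I}_\beta S=-W\chi.
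\]
Now \eqref{2.13} shows that $\chi=\T(W\chi)$. Thus the columns of $\chi$ lie in $\mathcal{N}$.

By Lemma \ref{lm3.3} again, $\chi=-(\D F)B^T$ for a constant matrix $B$. In other words, $(\D F)(\hat Z+B)^T=-2\alpha F\,I$. Transposing and multiplying by $\D F$, we get
\[
\hat Z+B=-\frac{2\alpha F}{|\nabla_ZF|^2}\,\D F\quad\text{a.e.}
\]
Hence $B=\hat Y$ for some $Y\in\R^{1+n}$, and
\[
\nabla_Z\log F=-2\alpha\frac{Z+Y}{|Z+Y|^2}.
\]
The left side is bounded on $\{y>0\}$, so $Y_0>0$ and $F=c|Z+Y|^{-2\alpha}$. On $G$ this reads
\[
u(x,t)=c\Big[\Big(Y_0+\frac{|x|^2}{4}\Big)^2+|t+Y'|^2\Big]^{-\alpha},
\]
which is the assertion. \qed

\medskip
It remains to know that extremals exist. The argument is the standard one of \cite{lieb,fl}, and we include it for completeness.

\begin{lemma}\label{lm3.4}
The optimal constant $C_*$ in \eqref{1.2} is attained by a pair $f=g\geq0$.
\end{lemma}

\begin{proof}
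Since $K$ is positive semidefinite and has a positive kernel, there are $f_i\geq0$ with $\|f_i\|_p=1$ and $\int f_iKf_i\to C_*$. Let $\|f\|_*=\sup_B|B|^{-1/p'}\int_Bf$, the supremum being over all balls, and let $\mathcal{M}$ be the Hardy-Littlewood maximal operator. A dyadic decomposition gives
\[
Kf\leq C\big(R^{Q-\lambda}\mathcal{M}f+R^{-\lambda/2}\|f\|_*\big)\qquad\text{for all }R>0.
\]
We optimize in $R$ and use the maximal theorem \cite{fs2} to get $\|Kf\|_{p'}\leq C\|f\|_p^{p-1}\|f\|_*^{2-p}$. So after translations and dilations, and along a subsequence, $f_i\rightharpoonup f\neq0$ in $L^p$.

The kernel $\rho^{-\lambda}$ is the sum of a function in $L^{p'}$ and a function of arbitrarily small $L^1$ norm. Hence we may assume that $v_i=Kf_i/C_*$ converges a.e. We have $\|v_i\|_{p'}\leq1$ and $\int f_iv_i\to1$. So the nonnegative functions $f_i^p/p+v_i^{p'}/p'-f_iv_i$ tend to zero in $L^1$, and a.e.\ along a subsequence. This forces $f_i$ to converge a.e., necessarily to $f$.

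Let $\theta=\|f\|_p^p\in(0,1]$. The Brezis-Lieb lemma \cite{bl} gives $\|f_i-f\|_p^p\to1-\theta$. Expanding $\int f_iKf_i$ around $f$, we obtain $1\leq\theta^{2/p}+(1-\theta)^{2/p}$. Since $p<2$, we have $\theta=1$, and $f_i\to f$ in $L^p$.
\end{proof}

\textbf{Proof of Theorem \ref{th1.2}.} Let $f,g\geq0$ be an extremal pair with $\|f\|_p=\|g\|_p=1$. Then $\int(f-g)K(f-g)\leq0$, so $Kf=Kg$ by Lemma \ref{lm2.1}. Equality in H\"older's inequality gives $Kg=C_*f^{p-1}$ and $Kf=C_*g^{p-1}$. Hence $f=g>0$. After multiplying $f$ by a constant, $u=f^{p-1}$ solves $u=K(u^q)$.

Let $\varphi$ be as in \eqref{1.3}. The terms of order $\ep^2$ in
\[
\int_G(f+\ep\varphi)K(f+\ep\varphi)\,d\xi\leq C_*\|f+\ep\varphi\|_p^2
\]
give $\int\varphi K\varphi\leq(p-1)\int f^{p-2}\varphi^2$, which is \eqref{1.3}. By Theorem \ref{th1.4}, $f$ is a multiple of $w^{-\beta}$, up to translation and dilation. For a complex extremal pair, this applies to $|f|$ and $|g|$, and the phases are constant because the kernel is positive. By Lemma \ref{lm3.4} and invariance, all these pairs are indeed extremal.

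In particular $K(w^{-\beta})=c\,w^{-\alpha}$, and letting $\rho\to\infty$ shows that $c=\int_Gw^{-\beta}$. Integrating first in $t$ and then in $x$, we find for $2r>h$
\[
\int_Gw^{-r}d\xi=2^m\pi^{\frac{m+n}{2}}\frac{\Gamma(r-\frac n2)\Gamma(2r-h)}{\Gamma(r)\Gamma(2r-n)}=\frac{2^{m+n+1-2r}\pi^{\frac{m+n+1}{2}}\Gamma(2r-h)}{\Gamma(r)\Gamma(r-\frac{n-1}{2})}.
\]
Thus $\int_Gw^{-h}=V$, and $C_*=cV^{1-2/p}=C_{m,n,\lambda}$. \qed

\medskip
\textbf{Proof of Theorem \ref{th1.3}.} Take $\lambda=Q-2s$, so that $\gamma>0$. We first identify $K$ with a multiple of $\mathcal{L}_s^{-1}$, a fact which goes back to \cite{ch}. Consider central frequency $\mu$ and the eigenspace on which $-\Delta_G=(2j+N)|\mu|$. By Mehler's formula, twisted convolution with $e^{-\kappa_0|x|^2/4}$ acts there as multiplication by
\[
\Big(\frac{4\pi}{\kappa_0+|\mu|}\Big)^N\Big(\frac{\kappa_0-|\mu|}{\kappa_0+|\mu|}\Big)^j.
\]
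We also have
\[
\int_{|\mu|}^\infty(\kappa_0-|\mu|)^{\gamma+j-1}(\kappa_0+|\mu|)^{\gamma-1-N-j}d\kappa_0=(2|\mu|)^{-s}\frac{\Gamma(s)\Gamma(\gamma+j)}{\Gamma(\gamma+j+s)}.
\]
Since $\gamma=\frac m4+\frac{1-s}{2}$, formula \eqref{2.5} gives
\[
K=c_s\mathcal{L}_s^{-1},\qquad c_s=\frac{2^{m+n+1-2\alpha}\pi^{\frac{m+n+1}{2}}\Gamma(s)}{\Gamma(\alpha)\Gamma(\gamma)}.
\]
By the Cauchy-Schwarz inequality and Theorem \ref{th1.2},
\begin{equation}\label{3.4}
|\langle u,f\rangle|^2\leq\langle\mathcal{L}_su,u\rangle\langle\mathcal{L}_s^{-1}f,f\rangle\leq\frac{C_{m,n,\lambda}}{c_s}\langle\mathcal{L}_su,u\rangle\|f\|_p^2.
\end{equation}
This holds first for test functions, and then by density for $u\in W_0^{s,2}(G)$ and $f\in L^p(G)$. Taking the supremum over $f$ proves the inequality, because
\[
\frac{c_s}{C_{m,n,\lambda}}=4^s\,\frac{\Gamma(\beta)\Gamma(\gamma+s)}{\Gamma(\alpha)\Gamma(\gamma)}\,V^{\frac{2s}{Q}}.
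\]
Equality holds throughout \eqref{3.4} for $f=w^{-\beta}$ and $u=\mathcal{L}_s^{-1}f$, which is a multiple of $w^{-\alpha}$. Conversely, if $u\neq0$ gives equality, then \eqref{3.4} shows that $f=|u|^{q-1}u$ is extremal in Theorem \ref{th1.2}. Hence $u$ has the stated form. \qed

\begin{thebibliography}{99}

\bibitem{bu} A. Bonfiglioli, F. Uguzzoni, Nonlinear Liouville theorems for some critical problems on H-type groups, J. Funct. Anal. 207 (2004), 161--215.

\bibitem{bl} H. Brezis, E. H. Lieb, A relation between pointwise convergence of functions and convergence of functionals, Proc. Amer. Math. Soc. 88 (1983), 486--490.

\bibitem{clz1} M. Christ, H. Liu, A. Zhang, Sharp Hardy-Littlewood-Sobolev inequalities on quaternionic Heisenberg groups, arXiv:1407.3417.

\bibitem{clz2} M. Christ, H. Liu, A. Zhang, Sharp Hardy-Littlewood-Sobolev inequalities on octonionic Heisenberg group, arXiv:1407.3419.

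\bibitem{ch} M. Cowling, U. Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one, Invent. Math. 96 (1989), 507--549.

\bibitem{fk} J. Faraut, A. Kor\'anyi, Analysis on Symmetric Cones, Oxford University Press, 1994.

\bibitem{fo} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, Ark. Mat. 13 (1975), 161--207.

\bibitem{fs1} G. B. Folland, E. M. Stein, Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group, Comm. Pure Appl. Math. 27 (1974), 429--522.

\bibitem{fs2} G. B. Folland, E. M. Stein, Hardy Spaces on Homogeneous Groups, Princeton University Press, 1982.

\bibitem{fl} R. L. Frank, E. H. Lieb, Sharp constants in several inequalities on the Heisenberg group, Ann. of Math. 176 (2012), 349--381.

\bibitem{gv} N. Garofalo, D. Vassilev, Symmetry properties of positive entire solutions of Yamabe-type equations on groups of Heisenberg type, Duke Math. J. 106 (2001), 411--448.

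\bibitem{hw} F. Hang, X. Wang, A simpler proof of Frank and Lieb's sharp inequality on the Heisenberg group, arXiv:2211.10301.

\bibitem{jl} D. Jerison, J. M. Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem, J. Amer. Math. Soc. 1 (1988), 1--13.

\bibitem{k} A. Kaplan, Fundamental solutions for a class of hypoelliptic PDE generated by composition of quadratic forms, Trans. Amer. Math. Soc. 258 (1980), 147--153.

\bibitem{lz} Y. Liao, N. Zhou, Global classification and asymptotics for the CR Yamabe equation with an isolated singularity, arXiv:2612.26787.

\bibitem{lieb} E. H. Lieb, Sharp constants in the Hardy-Littlewood-Sobolev and related inequalities, Ann. of Math. 118 (1983), 349--374.

\bibitem{rt} L. Roncal, S. Thangavelu, An extension problem and trace Hardy inequality for the sublaplacian on H-type groups, Int. Math. Res. Not. 2020, no. 14, 4238--4294.

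\bibitem{wy} Y. Wang, Q. Yang, Sharp fractional Sobolev and related inequalities on H-type groups, arXiv:2406.16278.

\bibitem{xy} M. Xu, H. Yang, Isolated singularities of the CR Yamabe equation on the Heisenberg group II, arXiv:2612.32904.

\bibitem{y} Q. Yang, The optimal constant in the $L^2$ Folland-Stein inequality on the H-type group, arXiv:2301.03332.

\bibitem{zy} Z. Yang, Extremals and stability for the Folland-Stein inequality on H-type groups, arXiv:2609.30531.

\end{thebibliography}

\end{document}
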